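\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\pot}{\mathrm{pot}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divergence}{div}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Sharp Structure Conditions for the Homogenized $p$-Laplace Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the class of operators of $p$-Laplace type is closed under periodic or stochastic homogenization. In dimensions $d\ge3$ this is the case exactly for $2\le p\le4$, and in the plane exactly for $\frac43\le p\le4$. For all other~$p$ we find the optimal exponents of monotonicity and continuity of the homogenized operator. Systems are included. The counterexamples are weighted $p$-Laplacians whose weight lies between two positive constants. The same construction shows that for $p>4$ such equations can violate the strong comparison principle, already in the plane.
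\end{abstract}

\keywords{$p$-Laplacian; homogenization; strong monotonicity; strong comparison principle}
\subjclass[2020]{35B27, 35J92, 35B51, 35B65}

\maketitle

\section{Introduction}

This paper deals with the limit $\eps\to0$ in
\begin{equation}\label{eq:eps}
  -\divergence\big(A(x/\eps,\nabla u_\eps)\big)=-\divergence F\qquad\text{in }\Omega\subset\R^d,
\end{equation}
where $d\ge2$, $u_\eps\colon\Omega\to\R^n$, and $A$ is periodic or stationary ergodic in its first argument. The model is $A(x,Q)=a(x)|Q|^{p-2}Q$ with $1<p<\infty$ and a \emph{weight}~$a$, by which we always mean a measurable function between two positive constants. In general, we say that a Carath\'eodory field $A$ is \emph{of $p$-Laplace type} if $A(x,0)=0$ and
\begin{equation}\label{eq:structure}
\begin{aligned}
  (A(x,P)-A(x,Q))\cdot(P-Q)&\ge\Lambda^{-1}(\mu+|P|+|Q|)^{p-2}|P-Q|^2,\\
  |A(x,P)-A(x,Q)|&\le\Lambda\,(\mu+|P|+|Q|)^{p-2}|P-Q|
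\end{aligned}
\end{equation}
for some $\Lambda\ge1$, $\mu\ge0$ and all $P,Q\in\R^{n\times d}$. These are the conditions behind the $C^{1,\alpha}$-theory of scalar equations \cite{DiB83,Tol84,Lie91}.

It is classical that \eqref{eq:eps} homogenizes to $-\divergence\bar A(\nabla u)=-\divergence F$, see \cite{FM87,CDD90,JKO94,Pan97}. The basic structural question is whether $\bar A$ is again of $p$-Laplace type. To measure a possible loss, let $S:=\mu+|P|+|Q|$ and consider the inequalities
\begin{align}
  (\bar A(P)-\bar A(Q))\cdot(P-Q)&\ge c\,S^{p-m}|P-Q|^m,\tag{$\mathrm M_m$}\label{eq:M}\\
  |\bar A(P)-\bar A(Q)|&\le C\,S^{p-1-\kappa}|P-Q|^\kappa.\tag{$\mathrm C_\kappa$}\label{eq:C}
\end{align}
They become stronger as $m$ decreases and $\kappa$ increases, and \eqref{eq:structure} is the case $m=2$, $\kappa=1$. H\"older's inequality gives $m=\max\{2,p\}$ and $\kappa=\min\{1,p-1\}$. To our knowledge no better exponents were available for general coefficients. Clozeau and Gloria \cite[Sections~1.2 and~2.3]{CG23} discuss the problem for $p>2$. They expect that $(\mathrm M_2)$ can be lost and point out that they know no counterexample.

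We solve this problem for all $p$ and $d$. By Theorem~\ref{thm:positive}, the field $\bar A$ always satisfies \eqref{eq:M} and \eqref{eq:C} with
\begin{equation}\label{eq:exponents}
  m_p:=\max\Big\{2,\frac p2\Big\},\qquad
  \kappa_{p,d}:=\begin{cases}
    1&\text{if }p\ge2,\\
    \min\big\{1,\frac{2(p-1)}{2-p}\big\}&\text{if }p<2,\ d=2,\\
    p-1&\text{if }p<2,\ d\ge3.
  \end{cases}
\end{equation}
By Theorem~\ref{thm:negative}, neither exponent can be improved, not even for the periodic model case. In particular, the $p$-Laplace structure survives homogenization if and only if
\begin{equation}\label{eq:range}
  2\le p\le4\quad\text{for }d\ge3,\qquad\qquad \tfrac43\le p\le4\quad\text{for }d=2.
\end{equation}
For $p>4$ we also give a stationary ergodic counterexample whose weight has bounded derivatives of all orders, see Corollary~\ref{cor:smooth}.

The question matters because quantitative homogenization relies on the regularity of the homogenized solution. Earlier works have dealt with it through additional hypotheses. The two-scale expansions of Cherednichenko and Smyshlyaev \cite{CS04} require $(\mathrm M_2)$, Wang, Xu, and Zhao \cite{WXZ18} work under an extra structural assumption, and Wolf \cite{Wol22} assumes that the correctors are non-degenerate. Sufficient conditions for $(\mathrm M_2)$, in terms of the critical set of the correctors or of statistical isotropy, can be found in \cite{CS04,CG23}. Koch and Sch\"affner \cite{KS25} avoid the issue by proving gradient estimates for operators that lack strong monotonicity. For $\mu>0$ and $2\le p<\frac{2(d-1)}{d-3}$ (any $p\ge2$ if $d\le3$), the $C^{1,\alpha}$-regularity of scalar homogenized solutions follows from the theory of $(p,q)$-growth, see \cite[Section~1.3]{CG23}. Corollary~\ref{cor:C1a} provides it in the whole range~\eqref{eq:range}, for every $d$ and including $\mu=0$. Our examples also show that homogeneity of $A$ does not suffice for $(\mathrm M_2)$, contrary to a side remark in Section~1.2 of the arXiv version of~\cite{CG23}.

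The construction has a consequence outside homogenization. Manfredi \cite{Man88} proved that two ordered $p$-harmonic functions in a planar domain coincide as soon as they touch; see \cite{Lin19} for the problem in higher dimensions. Theorem~\ref{thm:scp} shows that for $p>4$ this becomes false once a weight is inserted.

Our starting point is the approach of Balci, Diening, and Weimar \cite{BDW20}, who treat the flux as an unknown with the same rights as the gradient. The monotonicity term is at once a shifted $p$-distance between gradients and a shifted $p'$-distance between fluxes. In the plane, the conjugate solution \cite{AL88,Ham92} exchanges the two, so that an estimate for exponents above~$2$ yields a dual one for exponents below~$2$. We apply this principle to averages of correctors instead of oscillations of $p$-harmonic functions. The estimate to be dualized comes from $2\times2$ minors, in the spirit of the compensated compactness bounds of Murat and Tartar \cite{Tar09}. A minor contains one factor of the gradient, while the square root of the monotonicity term contains $\frac{p-2}2$ such factors. This explains the threshold $p=4$.

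For the counterexamples we build a conjugate pair whose gradients vanish on a curve of dimension almost two, although the potential increases along this curve. Such functions go back to Whitney~\cite{Whi35}, and the geometry is that of the bi-Lipschitz parametrizations of Grushin planes by Romney and Vellis~\cite{RV17}. What we add is that such a function can be the corrector of a weighted $p$-Laplacian, and that the curve then almost insulates against small perturbations.

Section~\ref{sec:positive} contains the estimates for $\bar A$. Their optimality is proved in Section~\ref{sec:negative}, and Section~\ref{sec:scp} is devoted to the strong comparison principle.

\section{Structure of the Homogenized Field}\label{sec:positive}

We first fix the setting. Let $\T$ be a probability space with a measurable, measure preserving, ergodic action of $\R^d$, and let $\mean{\cdot}$ denote the expectation. Functions on $\T$ are identified with their realizations on $\R^d$. The periodic case is $\T=\R^d/\Z^d$. By $L^q_\pot$ we denote the closure in $L^q(\T)$ of the gradients of functions on $\T$ with bounded derivatives of all orders. A field in $L^{q'}(\T)$, where $q'=\frac q{q-1}$, is \emph{solenoidal} if it annihilates $L^q_\pot$. For matrix fields both notions are understood row by row. We write $f\lesssim g$ for $f\le Cg$, and $f\eqsim g$ for $f\lesssim g\lesssim f$. In this section the constants depend only on $d,n,p,\Lambda$.

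Let $A$ satisfy \eqref{eq:structure}. By the theory of monotone operators, for every $Q\in\R^{n\times d}$ there is exactly one $X_Q\in Q+L^p_\pot$ such that $\Sigma_Q:=A(\cdot,X_Q)$ is solenoidal. The homogenized field is
\[
  \bar A(Q):=\mean{\Sigma_Q}.
\]
Clearly $\bar A(0)=0$. In the periodic case $X_Q=\nabla h_Q$, where $h_Q-Qx$ is periodic, and we call $h_Q$ the \emph{corrector}. The goal of this section is the following result.

\begin{theorem}\label{thm:positive}
Let $1<p<\infty$ and let $A$ satisfy \eqref{eq:structure}. Then $\bar A$ satisfies \eqref{eq:M} with $m=m_p$ and \eqref{eq:C} with $\kappa=\kappa_{p,d}$. The constants depend only on $d,n,p,\Lambda$. In particular, $\bar A$ is of $p$-Laplace type in the range~\eqref{eq:range}.
\end{theorem}

We shall prove a single inequality and use it twice, once for the gradients and once for the fluxes.

\subsection{Gradients and fluxes}

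The first lemma is a form of the monotonicity estimates in \cite{DE08} and \cite[Section~2.1]{BDW20}. Products such as $s^{p-2}|X_1-X_2|^2$ are read as zero if $s=0$.

\begin{lemma}\label{lem:pointwise}
For $X_1,X_2\in\R^{n\times d}$ let $\Sigma_i:=A(x,X_i)$ and
\[
  s:=\mu+|X_1|+|X_2|,\qquad s_*:=\mu^{p-1}+|\Sigma_1|+|\Sigma_2|,\qquad
  \delta:=(\Sigma_1-\Sigma_2)\cdot(X_1-X_2).
\]
Then
\[
  s^p\eqsim\mu^p+\Sigma_1\cdot X_1+\Sigma_2\cdot X_2\eqsim s_*^{p'}
  \qquad\text{and}\qquad
  s^{p-2}|X_1-X_2|^2\eqsim\delta\eqsim s_*^{p'-2}|\Sigma_1-\Sigma_2|^2.
\]
\end{lemma}

\begin{proof}
Condition \eqref{eq:structure} with $Q=0$ gives $|\Sigma_i|\eqsim(\mu+|X_i|)^{p-2}|X_i|$ and $\Sigma_i\cdot X_i\eqsim(\mu+|X_i|)^{p-2}|X_i|^2$. The first claim follows by distinguishing $|X_i|\le\mu$ from $|X_i|>\mu$. Moreover, \eqref{eq:structure} gives $\delta\eqsim s^{p-2}|X_1-X_2|^2$ and $|\Sigma_1-\Sigma_2|\eqsim s^{p-2}|X_1-X_2|$. Since $s_*^{p'-2}\eqsim s^{2-p}$, the second claim follows.
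\end{proof}

For $e,z\in\R^d$ let $e\wedge z$ be the matrix with entries $e_iz_j-e_jz_i$. If $d=2$, we identify it with the number $e_1z_2-e_2z_1$. We recall the standard rules for averages of products.

\begin{lemma}\label{lem:products}
\begin{enumerate}
\item If $e\in\R^d+L^q_\pot$ and $g\in L^{q'}$ is solenoidal, then $\mean{g\cdot e}=\mean g\cdot\mean e$.
\item If $e,z\in\R^d+L^2_\pot$, then $\mean{e\wedge z}=\mean e\wedge\mean z$.
\item If $d=2$, then the identity in \textup{(b)} also holds for solenoidal $e,z\in L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds by definition. For smooth $\phi,\psi$ on $\T$, integration by parts gives $\mean{\partial_i\phi\,\partial_j\psi}=\mean{\partial_j\phi\,\partial_i\psi}$, and (b) follows by density. In the plane, a rotation by $\frac\pi2$ preserves $\wedge$ and turns a solenoidal field into a curl-free one. By the Weyl decomposition \cite[Chapter~7]{JKO94}, the curl-free fields in $L^2(\T)$ are the elements of $\R^2+L^2_\pot$. So (c) follows from~(b).
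\end{proof}

\subsection{The basic estimate}

The next definition does not specify which fields are the gradients.

\begin{definition}\label{def:adm}
Let $1<q<\infty$, $\nu\ge0$, and let $X_1,X_2\in L^q(\T)$ and $\Sigma_1,\Sigma_2\in L^{q'}(\T)$ take values in $\R^{n\times d}$. Put $s:=\nu+|X_1|+|X_2|$, $Z:=X_1-X_2$, and $\delta:=(\Sigma_1-\Sigma_2)\cdot Z$. We call $(X_1,X_2;\Sigma_1,\Sigma_2)$ \emph{$(q,\nu)$-admissible} if almost everywhere
\begin{equation}\label{eq:adm}
  |\Sigma_1|+|\Sigma_2|\lesssim s^{q-1},\qquad
  s^q\lesssim\nu^q+\Sigma_1\cdot X_1+\Sigma_2\cdot X_2,\qquad
  s^{q-2}|Z|^2\lesssim\delta,
\end{equation}
and if $\mean{g\cdot e}=\mean g\cdot\mean e$ for all rows $g$ of $\Sigma_1,\Sigma_2$ and all rows $e$ of $X_1,X_2$.
\end{definition}

With an admissible quadruple we associate the numbers
\[
  S:=\nu+|\mean{X_1}|+|\mean{X_2}|,\qquad
  \mathcal E:=\nu^q+\sum_{i=1}^2\mean{\Sigma_i}\cdot\mean{X_i},\qquad
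  D:=\mean\delta=\mean{\Sigma_1-\Sigma_2}\cdot\mean Z.
\]
Jensen's inequality and \eqref{eq:adm} give $S^q\le\mean{s^q}\lesssim\mathcal E\lesssim S\mean{s^q}^{1/q'}$. Therefore
\begin{equation}\label{eq:energy}
  S^q\eqsim\mean{s^q}\eqsim\mathcal E.
\end{equation}

\begin{proposition}\label{pro:basic}
Let $(X_1,X_2;\Sigma_1,\Sigma_2)$ be $(q,\nu)$-admissible with $S>0$. Then
\begin{equation}\label{eq:basic}
  \frac{|\mean Z|}{S}\lesssim\Big(\frac D{\mathcal E}\Big)^{1/r}
\end{equation}
holds with $r=\max\{2,q\}$. If $q\ge2$ and $\mean{e\wedge z}=\mean e\wedge\mean z$ for all rows $e,z$ of $X_1,X_2$, then it holds with $r=\max\{2,q/2\}$.
\end{proposition}

\begin{proof}
Let $r\ge2$. Since $|Z|\le s$, the last inequality in \eqref{eq:adm} yields
\begin{equation}\label{eq:Zpointwise}
  |Z|\le s\,(|Z|/s)^{2/r}\lesssim s^{1-q/r}\delta^{1/r}.
\end{equation}
By H\"older's inequality and \eqref{eq:energy} we obtain
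\begin{equation}\label{eq:weighted}
  \mean{s^\gamma|Z|}\lesssim\mean{s^q}^{\frac{\gamma+1}q-\frac1r}D^{\frac1r}
  \eqsim S^{\gamma+1}\Big(\frac D{\mathcal E}\Big)^{1/r}
  \qquad\text{whenever }\frac qr\le\gamma+1\le q.
\end{equation}
For $r=\max\{2,q\}$ we may take $\gamma=0$, which proves the first claim.

Now let $q\ge2$ and $r=\max\{2,q/2\}$. Then \eqref{eq:weighted} is available for $\gamma=1$ and $\gamma=q-1$, and we have to recover $\mean Z$ from these two weighted averages. All vectors $\bar g,\bar e,\bar z\in\R^d$ satisfy
\[
  (\bar g\cdot\bar e)\,\bar z_j=(\bar g\cdot\bar z)\,\bar e_j+\sum_{l=1}^d\bar g_l\,(\bar e\wedge\bar z)_{lj}.
\]
Let $g$ be a row of $\Sigma_i$, let $e$ be the corresponding row of $X_i$, and let $z$ be any row of $Z$. We apply the identity to their averages. The two product rules turn it into
\[
  \big(\mean g\cdot\mean e\big)\mean{z_j}=\mean{g\cdot z}\mean{e_j}+\sum_{l=1}^d\mean{g_l}\mean{(e\wedge z)_{lj}}.
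\]
We have $|g|\lesssim s^{q-1}$, $|e|\le s$, $|\mean e|\le S$, and $|\mean g|\lesssim S^{q-1}$ by \eqref{eq:energy}. Hence the right-hand side is bounded by a multiple of $S\mean{s^{q-1}|Z|}+S^{q-1}\mean{s|Z|}$. The same bound holds for $\nu^q|\mean{z_j}|$, because $\nu\le S$ and $\nu\le s$. We sum over all pairs $(g,e)$, add $\nu^q\mean{z_j}$, and arrive at
\[
  \mathcal E\,|\mean Z|\lesssim S\mean{s^{q-1}|Z|}+S^{q-1}\mean{s|Z|}
  \lesssim S^{q+1}\Big(\frac D{\mathcal E}\Big)^{1/r}.
\]
Since $\mathcal E\eqsim S^q$, this is \eqref{eq:basic}.
\end{proof}

\subsection{Duality and proof of Theorem~\ref{thm:positive}}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Let $P\ne Q$. By Lemmata~\ref{lem:pointwise} and~\ref{lem:products}(a), the quadruple $(X_P,X_Q;\Sigma_P,\Sigma_Q)$ is $(p,\mu)$-admissible, with
\[
  S=\mu+|P|+|Q|,\qquad\mathcal E\eqsim S^p,\qquad D=(\bar A(P)-\bar A(Q))\cdot(P-Q).
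\]
If $p\ge2$, then Lemma~\ref{lem:products}(b) provides the additional hypothesis of Proposition~\ref{pro:basic}. So \eqref{eq:basic} holds with $r=m_p$ for every $p$, and this is \eqref{eq:M}.

By the same lemmata, the dual quadruple $(\Sigma_P,\Sigma_Q;X_P,X_Q)$ is $(p',\mu^{p-1})$-admissible, with the same $\mathcal E$ and $D$. By \eqref{eq:energy}, its size $\mu^{p-1}+|\bar A(P)|+|\bar A(Q)|$ is comparable to $\mathcal E^{1/p'}\eqsim S^{p-1}$. If $d=2$ and $p'\ge2$, then the additional hypothesis holds by Lemma~\ref{lem:products}(c). Thus, with $r=\max\{2,p'\}$ for $d\ge3$ and $r=\max\{2,p'/2\}$ for $d=2$,
\[
  \Big(\frac{|\bar A(P)-\bar A(Q)|}{S^{p-1}}\Big)^r\lesssim\frac D{S^p}
  \le\frac{|\bar A(P)-\bar A(Q)|}{S^{p-1}}\,\frac{|P-Q|}S.
\]
This is \eqref{eq:C} with $\kappa=\frac1{r-1}=\kappa_{p,d}$.
\end{proof}

\subsection{Regularity of homogenized solutions}

\begin{corollary}\label{cor:C1a}
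Let $n=1$, let $A$ satisfy \eqref{eq:structure}, and let $p$ be in the range \eqref{eq:range}. Then there is $\alpha=\alpha(d,p,\Lambda)>0$ such that every weak solution $u\in W^{1,p}_\loc(\Omega)$ of $\divergence\bar A(\nabla u)=0$ belongs to $C^{1,\alpha}_\loc(\Omega)$.
\end{corollary}

\begin{proof}
For smooth $x$-independent fields with \eqref{eq:structure}, weak solutions obey interior $C^{1,\alpha}$-bounds in terms of their $W^{1,p}$-norm, with $\alpha=\alpha(d,p,\Lambda)$ and uniformly for bounded~$\mu$, see \cite{DiB83,Tol84,Lie91}. Let $\varrho_\eps$ be a standard mollifier and $B_\eps:=\varrho_\eps*\bar A-(\varrho_\eps*\bar A)(0)$. Since $p-2>-d$, we have $\varrho_\eps*(\mu+|\cdot|)^{p-2}\eqsim(\mu+\eps+|\cdot|)^{p-2}$. So by Theorem~\ref{thm:positive} the fields $B_\eps$ satisfy \eqref{eq:structure} with $\mu+\eps$ in place of $\mu$ and with a uniform constant.

On a ball $U\Subset\Omega$ let $u_\eps\in u+W^{1,p}_0(U)$ solve $\divergence B_\eps(\nabla u_\eps)=0$. These functions are bounded in $W^{1,p}(U)$, and
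\[
  \int_U\big(B_\eps(\nabla u_\eps)-B_\eps(\nabla u)\big)\cdot\nabla(u_\eps-u)\,dx
  =\int_U\big(\bar A(\nabla u)-B_\eps(\nabla u)\big)\cdot\nabla(u_\eps-u)\,dx\to0
\]
because $B_\eps(\nabla u)\to\bar A(\nabla u)$ in $L^{p'}(U)$. Hence $u_\eps\to u$ in $W^{1,p}(U)$, and $u$ inherits the uniform bounds.
\end{proof}

\section{Counterexamples}\label{sec:negative}

Constant coefficients already exclude $m<2$ and $\kappa>1$. In this section we show that the remaining values in \eqref{eq:exponents} are optimal as well.

\begin{theorem}\label{thm:negative}
Let $d\ge2$, $n\ge1$, and $\mu\ge0$, and consider $A(x,Q)=a(x)(\mu+|Q|)^{p-2}Q$.
\begin{enumerate}
\item If $p>4$ and $m<p/2$, then there is a $\Z^d$-periodic weight $a$ such that \eqref{eq:M} fails for every $c>0$.
\item If $\kappa_{p,d}<\kappa\le1$, then there is a $\Z^d$-periodic weight $a$ such that \eqref{eq:C} fails for every $C<\infty$.
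\end{enumerate}
Consequently, the fields of $p$-Laplace type are closed under homogenization if and only if \eqref{eq:range} holds.
\end{theorem}

All examples come from one planar construction. It depends on an integer $K\ge1$, for which we define
\[
  M:=8K+1,\qquad N:=M+2K^2,\qquad\lambda:=\frac MN,\qquad
  V_k:=\frac12\Big(\frac N{M^2}\Big)^k,\qquad\theta:=\frac{\log M}{\log N}.
\]
Then $\frac12<\theta<1$, and $\theta\to\frac12$ as $K\to\infty$. Note that
\begin{equation}\label{eq:numbers}
  \lambda^k=N^{-k(1-\theta)},\qquad V_k=\tfrac12N^{-k(2\theta-1)},\qquad
  V_k\lambda^{kp}=\tfrac12N^{-k\,m(\theta)},
\end{equation}
where $m(\theta):=2\theta-1+p(1-\theta)$ tends to $p/2$ as $K\to\infty$. From now on the implicit constants may depend on $K$, but never on $k$.

\begin{proposition}[Barrier]\label{pro:barrier}
Let $1<p<\infty$ and $K\ge1$. There exist a weight $a$ on $\R^2$, Lipschitz functions $h,z,\eta_k\colon\R^2\to\R$, and closed sets $E_k\subset\{|x_2|\le\frac14\}$, $k\ge0$, with the following properties.
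\begin{enumerate}
\item The functions $a$, $h-x_1$, $z$, $\eta_k$ and the sets $E_k$ are $1$-periodic in $x_1$. For $|x_2|>\frac14$ we have $a=1$, $h=x_1$, and $\nabla z=e_2$. Moreover, $\zeta:=z(0,\frac12)-z(0,-\frac12)>0$.
\item We have $a|\nabla h|^{p-2}\nabla h=(\partial_2z,-\partial_1z)$ almost everywhere. In particular, this field is divergence free.
\item The set $E_k$ has area $V_k$ per period, and $|\nabla h|\lesssim\lambda^k$ almost everywhere on $E_k$.
\item We have $0\le\eta_k\le1$, $\eta_k=0$ for $x_2\le-\frac14$, $\eta_k=1$ for $x_2\ge\frac14$, and $|\nabla\eta_k|\lesssim M^k\chi_{E_k}$.
\end{enumerate}
\end{proposition}

The proof occupies the next three subsections. The sets $E_k$ are nested winding pipes. We obtain $h$ and $z$ from a map that straightens all of them at once, and then make $\nabla h$ and $\nabla z$ orthogonal.

\subsection{Self-similar pipes}

In the square $[0,1]\times[-\frac12,\frac12]$ consider the three polygons
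\[
  T^0:=[0,1]\times[-\tfrac14,\tfrac14],\qquad
  T^\pm:=\big([0,\tfrac34]\times[-\tfrac14,\tfrac14]\big)\cup\big([\tfrac14,\tfrac34]\times\pm[0,\tfrac12]\big).
\]
They are a straight piece of pipe, a left turn, and a right turn, and each has area $\frac12$. Each meets the boundary of the square exactly in the middle halves of two sides, which we call its \emph{gates}. The gate on $\{x_1=0\}$ is the entrance and the other one is the exit. The rest of its boundary consists of two polygonal arcs, the left and the right \emph{wall}. A \emph{tile} is the image of one of these three model tiles under an orientation preserving similarity. A square with an ordered pair of distinct sides determines a tile.

We now subdivide a model tile $T$. Cut its square into $M^2$ equal squares, labelled by their column $i\in\{1,\dots,M\}$ and their row $l\in\{-4K,\dots,4K\}$. Consider the chain of $M$ squares that runs from $(1,0)$ to the center $(4K+1,0)$, and from there straight to the middle of the exit. For $i=2,4,\dots,2K$ replace the step from $(i,0)$ to $(i+1,0)$ by the detour
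\[
  (i,0),(i,1),\dots,(i,K),(i+1,K),\dots,(i+1,1),(i+1,0).
\]
The result is a chain of $M+2K^2=N$ distinct squares. The detours lie in $(0,\frac12)\times(-\frac14,\frac14)$. So the chain is contained in $T$, and it touches $\partial T$ only with one side of its first square and one side of its last square.

The chain enters and leaves each of its squares through two distinct sides. This defines $N$ tiles, the \emph{children} of $T$. Consecutive children intersect in a common gate. Other pairs of children are disjoint, since a tile meets the boundary of its square only in its gates. Thus the left walls of the children form a simple arc that crosses $T$ from the entrance to the exit, and the right walls form a second such arc, disjoint from the first. The two arcs cut $T$ into three simple polygons: the union of the children, and the left and right \emph{bank} of $T$. The boundary of a bank consists of $N+3$ \emph{marked arcs}, namely one wall of $T$, one wall of each child, and one segment in each gate of $T$.

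Children and banks of an arbitrary tile are defined by similarity. Let $T_{0,j}:=T^0+je_1$ for $j\in\Z$, and let $T_{k+1,Nj},\dots,T_{k+1,Nj+N-1}$ be the children of $T_{k,j}$ in their natural order. By induction, the exit of $T_{k,j}$ is the entrance of $T_{k,j+1}$, and there are no other intersections within generation~$k$. We set
\[
  E_k:=\bigcup_{j\in\Z}T_{k,j}.
\]
One period of $E_k$ consists of $N^k$ tiles of area $\frac12M^{-2k}$, so its area is $V_k$. As $V_k\to0$, the banks of the tiles of generations $l\ge k$ cover $E_k$ up to a null set.

\subsection{Straightening the pipes}

\begin{lemma}\label{lem:straighten}
There is a Lipschitz map $f=(f^1,f^2)\colon\R^2\to\R^2$ with $f(x+e_1)=f(x)+e_1$ and $f(x)=x$ for $|x_2|\ge\frac14$, such that for all $k\ge0$
\begin{equation}\label{eq:levels}
  E_k=\{|f^2|\le\tfrac14N^{-k}\}.
\end{equation}
Every bank of a tile of generation $k$ splits into finitely many triangles on which $f$ is affine with
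\begin{equation}\label{eq:Df}
  |\nabla f|\lesssim\lambda^k,\qquad\nabla f^1\wedge\nabla f^2\gtrsim\lambda^{2k}.
\end{equation}
\end{lemma}

\begin{proof}
The rectangles $R_{k,j}:=N^{-k}(T^0+je_1)$ are arranged in the same pattern as the tiles $T_{k,j}$. Their vertical sides serve as gates and their horizontal sides as walls. The children of $R_{k,j}$ are $R_{k+1,Nj},\dots,R_{k+1,Nj+N-1}$, and its banks are the two remaining rectangles, each with $N+3$ marked arcs.

By the piecewise linear Schoenflies theorem \cite[Chapters~3 and~5]{Moi77}, a piecewise affine homeomorphism between the boundaries of two simple polygons extends to a piecewise affine homeomorphism between the polygons, with finitely many pieces. We fix nine such maps. Three of them send the model tiles onto $R_{0,0}$, mapping each gate and each wall with constant speed onto its counterpart. The other six send the banks of the model tiles onto the corresponding banks of $R_{0,0}$, mapping each marked arc with constant speed onto its counterpart. Left walls go to left walls and entrances to entrances, so all nine maps preserve orientation. On their finitely many pieces the gradients are bounded and the Jacobians have a positive lower bound.

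Composition with similarities gives maps from $T_{l,j}$ onto $R_{l,j}$ and between their banks. These satisfy \eqref{eq:Df} with $l$ in place of $k$. Let $f_k$ be the identity outside $E_0$, the bank map on all banks of generations $l<k$, and the tile map on all tiles of generation~$k$. Adjacent pieces meet along a wall or a segment of a gate, and both maps send this arc with constant speed and in the same direction onto the same segment. Hence $f_k$ is a piecewise affine homeomorphism of the plane, and its Lipschitz constant is bounded independently of $k$.

For $k'\ge k$ we have $f_{k'}=f_k$ outside $E_k$ and $f_{k'}(T_{k,j})=R_{k,j}$. So $|f_{k'}-f_k|\le2N^{-k}$, and the uniform limit $f$ has all the stated properties.
\end{proof}

\subsection{Passing to a scalar weight}

The following lemma rests on the pyramid construction of Cellina \cite{Cel93} and Friesecke \cite{Fri94}.

\begin{lemma}\label{lem:orthogonal}
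Let $\xi_1,\xi_2\in\R^2$ satisfy $|\xi_i|\le L$ and $\xi_1\wedge\xi_2\ge1/L$, and let $U$ be an open triangle. Then there are Lipschitz functions $\psi_1,\psi_2$ vanishing outside $U$ such that $\xi_i':=\xi_i+\nabla\psi_i$ satisfy
\[
  \xi_1'\cdot\xi_2'=0,\qquad|\xi_i'|\le2L,\qquad\xi_1'\wedge\xi_2'\ge\frac1{2L}\qquad\text{a.e.\ in }U.
\]
\end{lemma}

\begin{proof}
Write $\xi_1=\alpha-\beta$ and $\xi_2=\alpha+\beta$. Then $|\alpha|,|\beta|\le L$, $\xi_1\cdot\xi_2=|\alpha|^2-|\beta|^2$, and $\xi_1\wedge\xi_2=2\,\alpha\wedge\beta$. If $|\alpha|=|\beta|$, we take $\psi_i=0$. Suppose that $|\beta|<|\alpha|$. Then $\beta$ is an interior point of the convex hull of the arc
\[
  \Gamma:=\{y\in\R^2:|y|=|\alpha|,\ \alpha\wedge y\ge\tfrac12\,\alpha\wedge\beta\},
\]
and hence of the convex hull of finitely many points $y_i\in\Gamma$. So $\psi_0(x):=(1+\min_i(y_i-\beta)\cdot x)_+$ is supported on a compact convex polygon, and $\beta+\nabla\psi_0\in\Gamma$ almost everywhere on it. By Vitali's theorem, disjoint translated and dilated copies of this polygon fill $U$ up to a null set. Let $\psi$ be the sum of the corresponding functions $r\psi_0((x-x_0)/r)$. Then $\beta+\nabla\psi\in\Gamma$ almost everywhere in $U$, and we take $\psi_1=-\psi$, $\psi_2=\psi$. If $|\alpha|<|\beta|$, we perturb $\alpha$ in the same way and take $\psi_1=\psi_2=\psi$.
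\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:barrier}]
Let $\Psi$ be the odd, locally absolutely continuous function with $\Psi'=1$ on $(\frac14,\infty)$ and $\Psi'=\lambda^{k(p-2)}$ on $(\frac14N^{-k-1},\frac14N^{-k})$. It is well defined since $\lambda^{p-2}/N=\lambda^{p-1}/M<1$. Put $z_0:=\Psi(f^2)$. By \eqref{eq:levels} and \eqref{eq:Df}, on the banks of generation $k$ we have
\[
  \nabla z_0=\lambda^{k(p-2)}\nabla f^2,\qquad|\nabla z_0|\lesssim\lambda^{k(p-1)}\le1.
\]
If we replace $\Psi'$ by zero on $[-\frac14N^{-k},\frac14N^{-k}]$, we obtain uniformly Lipschitz functions that converge uniformly to $z_0$. So $z_0$ is Lipschitz.

On each triangle of generation $k$ from Lemma~\ref{lem:straighten} we apply Lemma~\ref{lem:orthogonal} to $\xi_i:=\lambda^{-k}\nabla f^i$. By \eqref{eq:Df}, one value of $L$ works for all triangles. We make the same choice on triangles that differ by an integer multiple of $e_1$, and define on the triangle
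\[
  h:=f^1+\lambda^k\psi_1,\qquad z:=z_0+\lambda^{k(p-1)}\psi_2.
\]
Elsewhere we let $h:=f^1$ and $z:=z_0$. The corrections are uniformly Lipschitz and live on disjoint open sets, so $h$ and $z$ are Lipschitz. Almost everywhere on the banks of generation~$k$,
\[
  \nabla h\cdot\nabla z=0,\qquad\nabla h\wedge\nabla z>0,\qquad
  |\nabla h|\eqsim\lambda^k,\qquad|\nabla z|\eqsim\lambda^{k(p-1)}.
\]
Outside $E_0$ we have $\nabla h=e_1$ and $\nabla z=e_2$. Thus $(\partial_2z,-\partial_1z)$ is a positive multiple of $\nabla h$ almost everywhere, and $a:=|\nabla z|\,|\nabla h|^{1-p}\eqsim1$. This proves (a), (b), and (c), with $\zeta=2\Psi(\frac12)$. Finally, let
\[
  \eta_k:=\max\big\{0,\min\{1,\tfrac12+2N^kf^2\}\big\}.
\]
Then (d) follows from \eqref{eq:levels}, \eqref{eq:Df}, and $N^k\lambda^k=M^k$.
\end{proof}

\subsection{Two comparison estimates}

For $b,t\ge0$ we use the shifted N-functions of \cite{DE08},
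\[
  \varphi_b(t):=\int_0^t(b+r)^{p-2}r\,dr\eqsim(b+t)^{p-2}t^2.
\]
They are convex in $t$, and for $p<2$ they decrease in $b$. Uniformly in $b$ they satisfy Young's inequality
\begin{equation}\label{eq:young}
  \varphi_b'(r)\,t\le\eps\,\varphi_b(r)+c_\eps\,\varphi_b(t).
\end{equation}
For $\mu=0$, condition \eqref{eq:structure} gives
\begin{equation}\label{eq:shifted}
  (A(x,Q+Z)-A(x,Q))\cdot Z\eqsim\varphi_{|Q|}(|Z|),\qquad
  |A(x,Q+Z)-A(x,Q)|\lesssim\varphi_{|Q|}'(|Z|).
\end{equation}
The first estimate is the quasi-norm version of C\'ea's lemma from finite element analysis, cf.~\cite{DR07}.

\begin{lemma}\label{lem:cea}
Let $A$ be periodic and satisfy \eqref{eq:structure} with $\mu=0$. Then
\[
  D(P,Q):=(\bar A(P)-\bar A(Q))\cdot(P-Q)\eqsim\inf_w\big\langle\varphi_{|\nabla h_Q|}(|\nabla w|)\big\rangle,
\]
where $w\in W^{1,p}_\loc$ runs through all functions for which $w-(P-Q)x$ is periodic.
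\end{lemma}

\begin{proof}
By Lemma~\ref{lem:products}(a), we have $D(P,Q)=\mean{(\Sigma_P-\Sigma_Q)\cdot\nabla w}$ for every such $w$. For $w_0:=h_P-h_Q$ this and \eqref{eq:shifted} give $D(P,Q)\eqsim\mean{\varphi_{|\nabla h_Q|}(|\nabla w_0|)}$. For general $w$, \eqref{eq:shifted} and \eqref{eq:young} then give $D(P,Q)\le\frac12D(P,Q)+C\mean{\varphi_{|\nabla h_Q|}(|\nabla w|)}$.
\end{proof}

\begin{lemma}[Stability]\label{lem:stability}
Let $A$ satisfy \eqref{eq:structure} with $\mu\le1$. Let $X\in Q+L^p_\pot$, let $\Sigma\in L^{p'}$ be solenoidal, and assume that $\|X\|_p\le H$ and $\|A(\cdot,X)-\Sigma\|_{p'}\le\eps\le1$. Then
\[
  |\bar A(Q)-\mean\Sigma|\le C(d,n,p,\Lambda,H)\,\eps^{1/\max\{2,p'\}}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:energy} we have $\|X_Q\|_p\lesssim1+H$. Let $s_*$ and $\delta$ be as in Lemma~\ref{lem:pointwise} for the pair $X_Q,X$. Since $\Sigma_Q$ and $\Sigma$ are solenoidal, $\mean\delta=\mean{(\Sigma-A(\cdot,X))\cdot(X_Q-X)}\le C\eps$. As in \eqref{eq:Zpointwise}, we have $|\Sigma_Q-A(\cdot,X)|\lesssim s_*^{1-p'/r}\delta^{1/r}$ with $r=\max\{2,p'\}$. The claim follows by H\"older's inequality.
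\end{proof}

\subsection{Proof of Theorem~\ref{thm:negative}}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
It suffices to treat $n=1$. Indeed, if only the first row of $Q$ is non-zero, then the corrector of the system is the scalar corrector completed by zeros.

It also suffices to treat $\mu=0$. To see this, write $A_\mu$ for the field in the theorem. For $t>0$ we have $t^{1-p}\bar A_\mu(tQ)=\bar A_{\mu/t}(Q)$. Lemma~\ref{lem:stability}, applied to the corrector and the flux of $A_0$, shows that this tends to $\bar A_0(Q)$ as $t\to\infty$. So \eqref{eq:M} or \eqref{eq:C} for $\bar A_\mu$ would imply the same inequality for $\bar A_0$.

We restrict the objects of Proposition~\ref{pro:barrier} to $\{|x_2|\le\frac12\}$ and extend $a$, $E_k$, $h-x_1$, $z-\zeta x_2$, and $\eta_k-x_2$ periodically in $x_2$. By part~(a) of the proposition, $h$, $z$, and $\eta_k$ remain Lipschitz. If $d\ge3$, everything is taken independent of $x_3,\dots,x_d$. By part~(b), $h$ is the corrector for $Q=e_1$. In each of the following cases $Q\ne0$ is fixed and $P\to Q$ as $k\to\infty$, so that $S\eqsim1$.

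\emph{Case $p>4$:} Let $t:=N^{-k}$, $Q:=e_1$, and $P:=e_1+te_2$. We use $w:=t\eta_k$ in Lemma~\ref{lem:cea}. Its gradient vanishes outside $E_k$, and $|\nabla h|+|\nabla w|\lesssim\lambda^k$ on $E_k$. By \eqref{eq:numbers},
\begin{equation}\label{eq:degenerate}
  D(e_1+te_2,e_1)\lesssim V_k\lambda^{kp}\le t^{m(\theta)}.
\end{equation}
For large $K$ we have $m(\theta)>m$, and then \eqref{eq:M} fails as $k\to\infty$.

In the other two cases $p<2$, and we need lower bounds. Suppose that $|\nabla h_Q|\lesssim b$ on $E_k$, and that for every $w$ in Lemma~\ref{lem:cea} the mean value of $|\nabla w|$ over one period of $E_k$ is $\gtrsim b$. Since $\varphi_b$ is convex and decreases in $b$, Jensen's inequality yields
\begin{equation}\label{eq:lower}
  |\bar A(P)-\bar A(Q)|\,|P-Q|\ge D(P,Q)\gtrsim V_k\,b^p.
\end{equation}

\emph{Case $p<2$, $d\ge3$:} Let $t:=\lambda^k$, $Q:=e_1$, and $P:=e_1+te_3$. The set $E_k$ is invariant in the direction $e_3$, so the mean value of $\partial_3w$ over $E_k$ equals $t$. Hence \eqref{eq:lower} applies with $b=t$, and by \eqref{eq:numbers}
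\[
  |\bar A(P)-\bar A(Q)|\gtrsim V_k\,t^{p-1}\eqsim t^{\,p-1+\frac{2\theta-1}{1-\theta}}.
\]
For large $K$ the exponent is smaller than the given $\kappa>p-1$.

\emph{Case $p<\frac43$, $d=2$:} We take the barrier for the exponent $q:=p'>4$ and pass to the conjugate. Solving Proposition~\ref{pro:barrier}(b) for $\nabla h$ gives
\[
  a^{1-p}|\nabla z|^{p-2}\nabla z=(-\partial_2h,\partial_1h).
\]
So for the weight $a^{1-p}$, the function $z$ is the corrector for $Q:=\zeta e_2$. On $E_k$ it satisfies $|\nabla z|\lesssim b:=\lambda^{k(q-1)}$. Let $t:=\lambda^{k(q-2)}$ and $P:=Q+te_1$. The bounded field $(\partial_2\eta_k,-\partial_1\eta_k)$ is solenoidal and has average $e_1$. Therefore
\[
  t=\mean{\nabla w\wedge\nabla\eta_k}\lesssim M^k\mean{|\nabla w|\chi_{E_k}}.
\]
Since $M^kV_k=\frac12\lambda^{-k}$, the mean value of $|\nabla w|$ over $E_k$ is $\gtrsim t\lambda^k=b$. Now \eqref{eq:lower} and $b^p=\lambda^{kq}$ give
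\[
  |\bar A(P)-\bar A(Q)|\gtrsim V_k\lambda^{2k}\eqsim N^{-k}=t^{\frac1{(1-\theta)(q-2)}}.
\]
As $K\to\infty$ the exponent tends to $\frac2{q-2}=\kappa_{p,2}$, so it is eventually smaller than $\kappa$.
\end{proof}

\begin{remark}
The reduction to $\mu=0$ applies without change to the field $a(x)(1+|Q|^{p-2})Q$ studied in \cite{CG23}. Thus $(\mathrm M_2)$ holds for this model if $2\le p\le4$, and it can fail for every $p>4$.
\end{remark}

\subsection{Smooth weights}

In the stationary ergodic setting, the small scales of the barrier can be traded for large ones.

\begin{corollary}\label{cor:smooth}
Theorem~\ref{thm:negative}\textup{(a)} also holds with a stationary ergodic weight whose derivatives of each order are bounded by a deterministic constant.
\end{corollary}

\begin{proof}
As before we may assume $d=2$, $n=1$, and $\mu=0$, and also $m\ge2$. For a weight $b$ with homogenized field $\bar A_b$, the function $t\mapsto\bar A_b(e_1+te_2)\cdot e_2$ is continuous and strictly increasing by Theorem~\ref{thm:positive}, and it is onto $\R$ by homogeneity. Let $G_b$ be its inverse and
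\[
  H_b(\tau):=\tau^{-\frac1{m-1}}\big(G_b(\tau)-G_b(0)\big)>0,\qquad\tau>0.
\]
If \eqref{eq:M} holds, then $H_b$ is bounded. Let $a$ be the weight in \eqref{eq:degenerate}, with $m(\theta)>m$, translated so that $a=1$ for $|x_2|<\frac14$. We have $G_a(0)=0$ because $\mean{\partial_1z}=0$. So \eqref{eq:degenerate} shows that $H_a$ is unbounded. We need two approximation steps. In both we use that pointwise convergence of increasing bijections of $\R$ to another one carries over to the inverses.

First, let $a_l:=\varrho_1*(a(\cdot/l))$ for integers $l\ge8$. These weights are periodic, equal to $1$ for $|x_2|\le1$, and their derivatives of each order are bounded uniformly in $l$. Dilations do not change the homogenized field, so Lemma~\ref{lem:stability} gives $H_{a_l}\to H_a$ pointwise.

Second, let $b,b'$ be weights with integer periods and let $\gamma\in(0,1)$ be rational. Let $L$ be such that $\gamma L$ and $L$ are multiples of both periods. Denote by $b^L$ the $L$-periodic weight that equals $b'$ for $0\le x_2<\gamma L$ and $b$ for $\gamma L\le x_2<L$. We claim the lamination formula
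\begin{equation}\label{eq:laminate}
  G_{b^L}\to(1-\gamma)G_b+\gamma G_{b'}\qquad\text{pointwise as }L\to\infty.
\end{equation}
Fix $\tau$. The corrector of $b$ for $e_1+G_b(\tau)e_2$ and the stream function of its flux have the form $x_1+G_b(\tau)x_2+\phi$ and $-\tau x_1+\beta x_2+\psi$, with $\beta\in\R$ and periodic $\phi,\psi$. The same is true for $b'$. The coefficients of $x_1$ agree, so the affine parts can be joined continuously across the interfaces. We cut off the periodic parts within distance one from the interfaces. This yields a gradient $X$, bounded in $L^p$, with average $e_1+((1-\gamma)G_b(\tau)+\gamma G_{b'}(\tau))e_2$. It also yields a solenoidal field $\Sigma$ with $\mean\Sigma\cdot e_2=\tau$ and $\mean{|b^L|X|^{p-2}X-\Sigma|^{p'}}=O(1/L)$. Now \eqref{eq:laminate} follows from Lemma~\ref{lem:stability}.

Starting from $b_0:=1$ and $L_0:=1$, we construct $L_j$-periodic weights $b_j$ and numbers $\tau_j>0$ with
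\begin{equation}\label{eq:induction}
  H_{b_j}(\tau_i)>i\qquad\text{for }1\le i\le j.
\end{equation}
Given $b_j$, choose a rational $\gamma\in(0,2^{-j})$ such that $(1-\gamma)H_{b_j}(\tau_i)>i$ for $i\le j$. Next choose $\tau_{j+1}$, and then $l$, such that $\gamma H_{a_l}(\tau_{j+1})>j+1$. Let $b_{j+1}:=b^L$ for $b=b_j$, $b'=a_l$, and $L=L_{j+1}$. By \eqref{eq:laminate}, it satisfies \eqref{eq:induction} with $j+1$ in place of $j$ if $L$ is large. Both weights equal $1$ near the interfaces. So all $b_j$ equal $1$ for $|x_2|\le1$ and obey the same bounds as the $a_l$.

We regard the $b_j$ as functions on the inverse limit $\T$ of the tori $\R^2/L_j\Z^2$, equipped with its Haar measure. The action of $\R^2$ on this compact group is ergodic, because it has a dense orbit. Since $\mean{|b_{j+1}-b_j|}\lesssim2^{-j}$, the $b_j$ converge almost everywhere to a weight $b$, and its realizations inherit the bounds on the derivatives. By Lemma~\ref{lem:stability} and \eqref{eq:induction} we have $H_b(\tau_i)\ge i$ for all~$i$. Hence \eqref{eq:M} fails.
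\end{proof}

\section{Failure of the Strong Comparison Principle}\label{sec:scp}

Where $\nabla h=e_1$, a small perturbation costs quadratic energy. By \eqref{eq:degenerate}, a jump across the barrier costs only a higher power. We now show that infinitely many barriers can stop a perturbation completely.

\begin{theorem}\label{thm:scp}
Let $p>4$ and $\Omega:=(0,1)\times(-1,2)$. There exist a weight $b$ and two weak solutions $u,v\in W^{1,p}(\Omega)\cap C(\overline\Omega)$ of
\begin{equation}\label{eq:weighted-plap}
  \divergence\big(b(x)|\nabla u|^{p-2}\nabla u\big)=0
\end{equation}
such that $u\le v$ in $\Omega$ and $u=v$ in $\Omega\cap\{x_2\le0\}$, but $u\not\equiv v$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:scp}}

\begin{proof}
Fix $K$ with $m:=m(\theta)>2$, and take $a,h,\eta_k,E_k$ from Proposition~\ref{pro:barrier}, without extending them periodically in $x_2$. For $j\ge1$ the map $\Phi_j(x):=2^jx-\frac32e_2$ sends the strip $\{2^{-j}\le x_2\le2^{1-j}\}$ onto $\{|x_2|\le\frac12\}$. On this strip let $b:=a\circ\Phi_j$ and $u:=2^{-j}h\circ\Phi_j$. Elsewhere let $b:=1$ and $u:=x_1$. Then $u$ is Lipschitz. The field $b|\nabla u|^{p-2}\nabla u-e_1$ is a sum of uniformly bounded, divergence free fields with disjoint supports. So $u$ solves \eqref{eq:weighted-plap} in $\R^2$.

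For $\eps\in(0,\frac12]$ let $v$ be the solution in $\Omega$ with boundary values $u+\eps(x_2-1)_+$, and let $w:=v-u\not\equiv0$. As $p>2$, the function $w$ is continuous on $\overline\Omega$. It vanishes on $\partial\Omega\cap\{x_2\le1\}$, and $0\le w\le\eps$ by the weak comparison principle. Define
\[
  \omega_j:=2^j\max\{w(x):x\in\overline\Omega,\ x_2\le2^{1-j}\},\qquad j\ge1.
\]
We claim that, with $C_0$ independent of $j$ and $\eps$,
\begin{equation}\label{eq:recursion}
  \omega_{j+1}\le C_0\,2^j\omega_j^{m/2}\qquad\text{whenever }\omega_j\le1.
\end{equation}
We may assume $\omega_j>0$ and choose $k\ge0$ with $N^{-k-1}<\omega_j\le N^{-k}$. The function $\eta:=1-\eta_k\circ\Phi_j$ equals $1$ for $x_2\le\frac54\,2^{-j}$ and $0$ for $x_2\ge\frac74\,2^{-j}$. We test the difference of the two equations with $\eta^pw\in W^{1,p}_0(\Omega)$. By \eqref{eq:shifted}, \eqref{eq:young}, and $\eta^p\varphi_{|\nabla u|}(t/\eta)\le\varphi_{|\nabla u|}(t)$, we obtain the Caccioppoli estimate
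\[
  \int_\Omega\eta^p\varphi_{|\nabla u|}(|\nabla w|)\,dx\lesssim\int_\Omega\varphi_{|\nabla u|}(w|\nabla\eta|)\,dx.
\]

The integrand on the right vanishes outside $\Omega\cap\Phi_j^{-1}(E_k)$. This set has area $2^{-j}V_k$, and on it $|\nabla u|\lesssim\lambda^k$ and $w|\nabla\eta|\lesssim\omega_jM^k\le\lambda^k$. On the layer $I_j:=(0,1)\times(2^{-j},\frac54\,2^{-j})$ we have $\eta=1$ and $|\nabla u|=1$, and $\varphi_1(t)\ge t^2/2$. Together with \eqref{eq:numbers} this gives
\[
  \int_{I_j}|\nabla w|^2\,dx\lesssim2^{-j}V_k\lambda^{kp}\le2^{-j}N^{-km}\lesssim2^{-j}\omega_j^m.
\]
By Fubini's theorem, $I_j$ contains a horizontal segment of length one along which $w$ is absolutely continuous with $\int_0^1|\partial_1w|^2\,dx_1\lesssim\omega_j^m$. Since $w$ vanishes at its ends, $w\lesssim\omega_j^{m/2}$ on this segment. By the weak comparison principle the same bound holds in the part of $\Omega$ below it. This proves \eqref{eq:recursion}.

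Let $\beta:=\frac m2-1>0$ and $\rho:=2^{-1/\beta}$, and fix $\eps$ so small that $2C_0(2\eps)^\beta\le\rho$. We have $\omega_1\le2\eps$. If $\omega_j\le2\eps\rho^{j-1}$, then \eqref{eq:recursion} yields
\[
  \omega_{j+1}\le C_0\,2^j\,(2\eps)^\beta\,2^{1-j}\,\omega_j\le\rho\,\omega_j\le2\eps\rho^j.
\]
Hence $\omega_j\to0$, and therefore $w=0$ on $\Omega\cap\{x_2\le0\}$.
\end{proof}

\subsection{Remarks and open problems}

Adding dummy variables gives Theorem~\ref{thm:scp} in every dimension $d\ge2$. Passing to the conjugates of $u$ and $v$ shows that for $1<p<\frac43$ two different solutions of a planar weighted $p$-Laplace equation can agree on an open set. We do not claim that these conjugates are ordered. Our weights are discontinuous, so the problem for the unweighted $p$-Laplacian in dimensions $d\ge3$ is not affected.

\begin{question}
Does the strong comparison principle hold for \eqref{eq:weighted-plap} in the plane, for all weights, if $\frac43\le p\le4$?
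\end{question}

Outside the range \eqref{eq:range}, mollification of our weights and Lemma~\ref{lem:stability} show that the constants in $(\mathrm M_2)$ and $(\mathrm C_1)$ cannot both be controlled by $d,n,p,\Lambda$, even among smooth periodic weights. This does not exclude constants that depend on the weight.

\begin{question}
Let $d\ge3$ and $p\notin[2,4]$. Is there a smooth periodic weight whose homogenized field is not of $p$-Laplace type?
\end{question}

\end{document}
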